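\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bfD}{\mathbf{D}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfI}{\mathbf{I}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\bfW}{\mathbf{W}}
\newcommand{\Cay}{\operatorname{Cay}}
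\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Abelian Cayley High-Dimensional Expanders\\ of Logarithmic Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct explicit weighted Cayley complexes over $\bF_2^n$, in every dimension, that have degree $O(n)$ and two-sided local spectral expansion at most $1/2-\delta$ for an absolute constant $\delta>0$. This degree is logarithmic in the number of vertices, which is optimal even for Cayley graphs. The value $1/2$ is the threshold below which local expansion implies global expansion. Earlier abelian constructions of degree $O(n)$ did not cross it, and the sparsest ones that did had degree a large polynomial in $n$. Our complexes are generated by Grassmannian expanders with $O(n)$ faces that span $\bF_2^n$. This answers a question of Golowich for rank $1$ and expansion below $1/2$. We do not obtain arbitrarily small expansion.

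The main ingredient is a family of constant-rate codes over $\bF_q$, defined on bounded-degree expanders with second eigenvalue $O(1/q)$, whose local views are Reed--Solomon codewords of length $q$ and degree only $O(\log q)$. The expanders come from three elementary maps of affine $3$-space, one of which is twisted by the Frobenius automorphism. The proof of the rate bound is short and elementary.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

A connected Cayley graph over $\bF_2^n$ needs at least $n$ generators, and $O(n)$ random generators already give an expander \cite{AR94}. It is natural to ask whether high-dimensional expanders (HDXs) over $\bF_2^n$ can be equally sparse. Random generators do not help here. The triangles of a Cayley complex come from relations $x+x'+x''=0$ among its generators, and a small random set has no such relations. An HDX needs so many relations that they outnumber the generators, and yet the generators must still span a space of large dimension.

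Golowich~\cite{Gol23} showed that such generating sets can be obtained from expanding Grassmannian complexes, and constructed Cayley HDXs of degree $2^{O(\sqrt n)}$. The first open question of that paper asks whether a Grassmannian HDX spanning $\bF_2^n$ can have only $O(n)$ vertices, which would give Cayley HDXs of optimal degree. Dikstein, Liu and Wigderson~\cite{DLW25} lowered the degree to $2^{n^\epsilon}$, and Mao~\cite{Mao26} recently reached degree $n^{O(1)}$ in dimension two. All of these constructions have arbitrarily good expansion. However, nothing sparser was known even if one asks only that the links have expansion bounded below $1/2$, the weakest bound that implies global expansion.

In this paper we cross the threshold $1/2$ with degree $O(n)$. The proof has two independent parts. We first construct codes of constant rate whose parity checks form an expander with second eigenvalue exponentially small in the check weight. We then break these checks into checks of weight three. The second step tolerates any second eigenvalue that is polynomially small in the check weight, so the first step leaves plenty of room.

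\subsection{Background}
\label{sec:background}

We use the terminology of \cite{Gol23}. A \textbf{simplicial complex $Y$ of rank $r$} is given by a probability distribution on sets of size $r+1$. Its \textbf{faces} are the subsets of sets in the support, and $Y(i)$ is the collection of faces of size $i+1$. The \textbf{degree} of $Y$ is the largest number of faces that contain a single vertex.

\begin{definition}
Let $y\in Y(i)$ with $-1\le i\le r-2$. Sample a top face conditioned on containing $y$, and then sample two distinct vertices of it outside $y$. The law of this pair is a weighted graph, the \textbf{1-skeleton graph of the link} of $y$. Let $\lambda^{(i)}(Y)$ be the largest absolute value of a nontrivial random walk eigenvalue of any such graph with $y\in Y(i)$. The \textbf{local expansion} of $Y$ is $\lambda(Y)=\max_{-1\le i\le r-2}\lambda^{(i)}(Y)$.
\end{definition}

A \textbf{Cayley complex over $\bF_2^n$} is a simplicial complex with vertex set $\bF_2^n$ whose distribution is invariant under translation. In rank $2$, Cayley complexes correspond to the following objects.

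\begin{definition}
A \textbf{rank-1 Grassmannian complex} $X$ in $\bF_2^n$ is given by a probability distribution on $2$-dimensional subspaces. We write $X(1)$ for its support and $X(0)$ for the set of nonzero vectors in these subspaces. Let $(x,x')$ be a uniformly random ordered basis of a random subspace. The law of $(x,x')$ is a weighted graph $\bfG_X$ on $X(0)$, and $\lambda(X)$ denotes its expansion. We call $X$ \textbf{$\epsilon$-biased} if $|\bE(-1)^{u\cdot x}|\le\epsilon$ for every nonzero $u\in\bF_2^n$. Finally, $\Cay(\bF_2^n,X)$ is the rank-2 Cayley complex with random top face $\{v,v+x,v+x'\}$, where $v$ is uniform in $\bF_2^n$.
\end{definition}

Every vertex link of $\Cay(\bF_2^n,X)$ is a copy of $\bfG_X$. Oppenheim's trickle-down theorem \cite{Opp18} says that a connected complex with $\lambda^{(0)}\le\lambda<1$ has $\lambda^{(-1)}\le\lambda/(1-\lambda)$, which is informative exactly when $\lambda<1/2$.

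Reaching $1/2$ itself is easy, and can be done with products of arbitrary expander graphs \cite{LMY20,Gol21}. Using such a product, Mao~\cite{Mao26} obtains weighted rank-$r$ Cayley complexes with $O_r(n)$ generators and $\lambda^{(r-2)}\le1/r$, and hence $\lambda^{(0)}\le1/2$. Other sparse Cayley complexes, including those of \cite{Con19,CTZ20} and a construction of Vadhan described in \cite{Gol23}, do not go below $1/2$ either. Going below $1/2$ has been much more expensive. The random geometric complexes of \cite{LMSY23} and the Johnson complexes of \cite{DLW25} do so with degree polynomial in the number of vertices. The best previous degree bound for Cayley complexes over $\bF_2^n$ is Mao's $n^{O(\log(2+1/\lambda))}$, in which the exponent is at least $24$ when $\lambda<1/2$.

\subsection{Main results}

\begin{theorem}[Informal statement of Theorem~\ref{thm:main}]
\label{thm:maininf}
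There is an absolute constant $\delta>0$ such that for every $r\ge2$ and every sufficiently large $n$, there is an explicit rank-$r$ Cayley complex $Y$ over $\bF_2^n$ with degree $O_r(n)$ and $\lambda(Y)\le1/2-\delta$.
\end{theorem}

Here and below, \emph{explicit} means that the faces containing $0$ and their probabilities can be listed deterministically in time polynomial in $n$. Theorem~\ref{thm:maininf} is a consequence of the following result, which achieves the sparsity asked for in \cite{Gol23}.

\begin{theorem}[Informal statement of Theorem~\ref{thm:grass}]
\label{thm:grassinf}
For every $\epsilon>0$ there is $\delta>0$ such that for every sufficiently large $n$, there is an explicit $\epsilon$-biased rank-1 Grassmannian complex $X$ spanning $\bF_2^n$ with $|X(0)|+|X(1)|=O_\epsilon(n)$ and $\lambda(X)\le1/2-\delta$.
\end{theorem}

As anticipated in \cite{Gol23}, optimal sparsity also gives large homology. In Corollary~\ref{cor:hom} we obtain $N$-vertex abelian Cayley complexes with local expansion $1/2-\delta$ and $1$-homology of dimension $\Omega(\sqrt N)$.

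\begin{remark}
\label{rem:limits}
Our results have three limitations. First, the constant $\delta$ is tiny (we verify $\delta=2^{-80}$ in Theorem~\ref{thm:maininf}), whereas the denser constructions of \cite{Gol23,DLW25,Mao26} have arbitrarily small $\lambda$. Second, our complexes have nonuniform weights, as do the linear-degree complexes of \cite{Mao26}. Third, our complexes of rank $r>2$ are built from those of rank $2$ by a product operation. They satisfy $\lambda^{(i)}<4/(i+8)$, which for $r>2$ is weaker at the top level than $\lambda^{(r-2)}<1/r$.
\end{remark}

\subsection{Codes of logarithmic local degree}
\label{sec:codesinf}

Consider a code $C\subseteq\bF_q^\Omega$ together with a family of maps $L:\bF_q\to\Omega$, which we call lines, such that every codeword is a polynomial of degree less than $m$ along every line. Two points on a random line define a graph on $\Omega$. We want $C$ to have constant rate while the second eigenvalue of this graph is far smaller than $1/m$.

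\begin{theorem}[Informal statement of Theorem~\ref{thm:code}]
\label{thm:codeinf}
For every sufficiently large $q=2^f$, there is an infinite family of such codes with $O_q(|\Omega|)$ lines, local degree $O(\log q)$, second eigenvalue $O(1/q)$, and rate $\Omega_q(1)$.
\end{theorem}

The set $\Omega$ is an orbit, on tuples of vectors $v\in\overline{\bF}_2^{\,3}$, of the group generated by the operations
\begin{equation}
\label{eq:ops}
v_1\leftarrow v_1+av_2,\qquad v_2\leftarrow v_2+bv_3,\qquad v_3\leftarrow v_3+c\sqrt{v_1}\qquad(a,b,c\in\bF_q).
\end{equation}
This is a variant of the groups of Kaufman and Oppenheim~\cite{KO18}, in which the inverse of Frobenius takes the place of a polynomial variable. Caprace and Kassabov~\cite{CK23} study similar triangular actions.

Our codes are accordingly relatives of the codes of Dinur, Liu and Zhang~\cite{DLZ25}, who place Reed--Solomon constraints on Kaufman--Oppenheim complexes. They prove constant rate by counting constraints when the local degree exceeds $2q/3$, and they leave the rate at lower degrees open. Several recent works go beyond counting. Kopparty and Tamo~\cite{KT26} do so on graphs of growing degree, and Li~\cite{Li26} does so with lifted Reed--Solomon local codes. Li's paper also describes concurrent arithmetic constructions of multiplicative codes by Gay and Jeronimo and by Li, Li, Han and Liu, the latter of which uses Moore determinants, as we do. We know of no earlier construction with local degree polylogarithmic in the inverse of the second eigenvalue.

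\subsection{Grassmannian expanders generated by codes}

We turn a long parity check into triangles in the usual way, by introducing its partial sums as new coordinates. Each triangle consists of a partial sum, the next term, and the next partial sum. The analysis rests on the identity
\begin{equation}
\label{eq:heron}
2(xy+yz+zx)-(x^2+y^2+z^2)=4xy-(z-x-y)^2.
\end{equation}
If $x,y,z$ are the values of a function on a random triangle, then the left side has nonnegative mean exactly when the function has Rayleigh quotient at least $1/2$. In our triangles the next term is nearly uncorrelated with the current partial sum, so the contribution of $4xy$ is negligible. A function with Rayleigh quotient near $1/2$ must therefore be nearly additive along the check.

However, after $m$ terms the partial sum is a uniformly random linear functional on the local code, and adding a further term leaves its distribution unchanged. No nonzero real function can be additive at that step. This forces a gap below $1/2$ of size $1/\mathrm{poly}(m)$.

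\subsection{Overview of rate proof}

A point of $\Omega$ is a pair $(B,v)$, where $B$ is a $3\times3f$ matrix from a bounded set and $v$ is a vector. We show that any function on one fiber $\{B=B_0\}$ extends to a codeword. Interpolation gives a polynomial $P(v)$ with the right values on the fiber, but its degree along lines is unbounded. We lower this degree by extracting $Q$th roots, for a large power $Q$ of $2$.

To make this possible, we deform the map $v\mapsto v^q$ to an additive map $\phi_Z$ that depends on a matrix $Z$ of $9f$ variables and reduces to $v\mapsto v^q$ at $Z=B$. After $e=\log_2Q$ iterations, $v$ appears only through $Q$th powers. Hence we can write
\[
P(\phi_Z^e(v))=\sum_{\mu\in\{0,\dots,Q-1\}^{9f}}Z^\mu\,G_\mu(Z,v)^Q .
\]
The functions $G_\mu(B,v)$ are our codewords. Each $G_\mu^Q$ can be read off from the Taylor coefficients of the left side, in $Z$, of order at most $9fQ$. The key estimate, Lemma~\ref{lem:stable}, shows that each order of the Taylor expansion costs only $O(1)$ in the degree along a line, however large $e$ is. So $G_\mu^Q$ has degree $O(fQ)$ along lines, and $G_\mu$ has degree $O(f)$.

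Although the proof uses no algebraic geometry, it borrows ideas from there. The maps $\phi_Z$ are deformations of a supersingular $t$-module in the sense of Anderson~\cite{And86}. Evaluating at supersingular points goes back to Tsfasman, Vl\u{a}du\c{t} and Zink~\cite{TVZ82}; see \cite{Mae26} for a recent version in higher dimension. The operators $G\mapsto G_\mu$ are the Cartier operators familiar from Christol's theorem~\cite{Chr79}, and our use of them is modeled on Frobenius proofs of global generation \cite{Smi97,Kee08}.

\subsection{Open questions}

\begin{itemize}
\item Is degree $O_\lambda(n)$ possible for every $\lambda>0$, or is there a positive lower limit on the expansion of Cayley complexes of linear degree?
\item Does Theorem~\ref{thm:grassinf} extend to Grassmannian complexes of higher rank? Relatedly, is $\lambda^{(r-2)}\le 1/r-\delta_r$ possible with degree $O_r(n)$ when $r\ge3$?
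\item Can the local degree in Theorem~\ref{thm:codeinf} be made $o(\log q)$, or even independent of $q$?
\end{itemize}

\subsection{Organization}

Section~\ref{sec:prelim} collects standard facts and defines line codes. Section~\ref{sec:code} constructs the codes of Theorem~\ref{thm:codeinf}. Section~\ref{sec:grass} converts them into Grassmannian expanders. Section~\ref{sec:simp} deduces Theorem~\ref{thm:maininf}, and Section~\ref{sec:hom} gives the application to homology.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Expander graphs}

We identify a weighted graph $\bfG$, possibly with loops, with the law of an exchangeable pair $(x,x')$ of vertices. Its random walk operator is $\bfW F(x)=\bE[F(x')\mid x]$. For random variables we write $\langle F,G\rangle=\bE[FG]$ and $\|F\|^2=\bE[F^2]$, and we view a function $F$ on the vertices as the random variable $F(x)$. The \textbf{expansion} $\lambda(\bfG)$ is the norm of $\bfW$ on functions of mean zero.

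A \textbf{projection} of $\bfG$ is the law of $(\pi(x),\pi(x'))$ for some map $\pi$. The \textbf{tensor product} of two graphs is obtained by sampling their pairs independently.

\begin{lemma}[Standard]
\label{lem:standard}
If $\bfG'$ is a projection of $\bfG$, then $\lambda(\bfG')\le\lambda(\bfG)$. For any two graphs, $\lambda(\bfG_1\otimes\bfG_2)=\max\{\lambda(\bfG_1),\lambda(\bfG_2)\}$. A rank-1 Grassmannian complex $X$ in $\bF_2^n$ is $\epsilon$-biased if and only if $\lambda^{(-1)}(\Cay(\bF_2^n,X))\le\epsilon$.
\end{lemma}

The three statements follow by pulling back test functions, by multiplying eigenvalues, and by diagonalizing in the Fourier basis. Note that if $X$ is $\epsilon$-biased for some $\epsilon<1$, then $X(0)$ spans $\bF_2^n$.

\subsection{Line codes}

\begin{definition}
\label{def:linecode}
Let $2\le m\le q$ and $\gamma\ge0$. A \textbf{$(q,m,\gamma)$-line code} consists of a finite set $\Omega$, a multiset $\cL$ of maps $\bF_q\to\Omega$ called \textbf{lines}, and an $\bF_q$-linear code $C\subseteq\bF_q^\Omega$, with the following properties. Below, $L$ is uniform in $\cL$.
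\begin{enumerate}
\item For every $t\in\bF_q$, the point $L(t)$ is uniform in $\Omega$.
\item For all $t\ne t'$ and every $\varphi:\Omega\to\bR$ of mean zero, $\bE[\varphi(L(t))\varphi(L(t'))]\le\gamma\|\varphi\|^2$.
\item The composition of any codeword with any line is a polynomial of degree less than $m$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{lem:distance}
A nonzero codeword of a $(q,m,\gamma)$-line code vanishes on at most a $\gamma+m/q$ fraction of $\Omega$.
\end{lemma}
\begin{proof}
Let $\rho>0$ be the fraction of points where the codeword is nonzero. Consider the probability that it is nonzero at both $L(t)$ and $L(t')$, for a random line $L$ and random distinct $t,t'$. By properties 1 and 3 this is at least $\rho(1-\frac{m-1}{q-1})\ge\rho(1-m/q)$. By properties 1 and 2 it is at most $\rho^2+\gamma\rho$. Hence $\rho\ge1-\gamma-m/q$.
\end{proof}

\section{Line codes from a Frobenius twist}
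\label{sec:code}

\subsection{Construction}

Fix $f\ge10$. Let $q=2^f$, so that $100f\le q$, and let $\bK$ be the algebraic closure of $\bF_2$. For a matrix $M$ over a commutative $\bK$-algebra, $M^{[i]}$ denotes the result of raising every entry to the power $2^i$. For matrices over $\bK$ we also allow $i<0$. Let $E_{ij}$ be the $3\times3$ matrix units.

For $a,b,c\in\bF_q$, the operations in~(\ref{eq:ops}) are the additive bijections of $\bK^3$ given by
\[
h_1(a)v=v+aE_{12}v,\qquad h_2(b)v=v+bE_{23}v,\qquad h_3(c)v=v+cE_{31}v^{[-1]}.
\]
Each $H_i=\{h_i(a):a\in\bF_q\}$ is a group isomorphic to $(\bF_q,+)$. Let $\Gamma=\langle H_1,H_2,H_3\rangle$, and put
\[
g(a,b,c)=h_2(b)h_1(a)h_3(c).
\]
Elements of $\Gamma$ commute with $v\mapsto v^{[f]}$, so they preserve $\bF_{q^j}^3$ for every $j$.

A \textbf{frame} is a matrix $B\in\bF_q^{3\times3f}$ whose columns form an $\bF_2$-basis of $\bF_q^3$. There are fewer than $2^{9f^2}$ frames. The group $\Gamma$ acts on frames column by column, and hence acts with finite orbits on pairs $(B,v)$ of a frame and a vector $v\in\bK^3$.

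\begin{definition}
\label{def:code}
Fix a frame $B_0$. Let $\xi_0=0$ and $\xi_1=1$, and for $\ell\ge2$ choose $\xi_\ell\in\bK$ with $\xi_\ell^q+\xi_\ell=\xi_{\ell-1}$. For $\ell\ge0$, define the following.
\begin{itemize}
\item $\Omega_\ell$ is the $\Gamma$-orbit of $(B_0,(\xi_\ell,0,0)^\top)$.
\item $\cL_\ell$ contains one line $t\mapsto g(\mathbf u+t\mathbf u')x$ for each $x\in\Omega_\ell$ and $\mathbf u,\mathbf u'\in\bF_q^3$.
\item $C_\ell$ consists of all $w:\Omega_\ell\to\bF_q$ such that for every $x\in\Omega_\ell$, the function $(a,b,c)\mapsto w(g(a,b,c)x)$ on $\bF_q^3$ is given by a polynomial of total degree less than $100f$.
\end{itemize}
\end{definition}

\begin{theorem}
\label{thm:code}
For every $\ell\ge1$, the triple $(\Omega_\ell,\cL_\ell,C_\ell)$ is a $(q,100f,22/q)$-line code with
\[
|\cL_\ell|=q^6|\Omega_\ell|\qquad\text{and}\qquad\dim_{\bF_q}C_\ell\ge2^{-9f^2}|\Omega_\ell|.
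\]
Moreover, $|\Omega_0|<2^{9f^2}$ and $\ell\le[\bF_2(\xi_\ell):\bF_2]\le|\Omega_\ell|\le q^3|\Omega_{\ell-1}|$.
\end{theorem}

We will use the following commutator formula, which holds for additive maps $N,N'$ of $\bK^3$:
\begin{equation}
\label{eq:comm}
N^2=N'^2=N'N=0\quad\Longrightarrow\quad[1+N,1+N']=1+NN'.
\end{equation}
Under the same hypothesis, $1+NN'$ commutes with both $1+N$ and $1+N'$.

\begin{proof}[Proof of Theorem~\ref{thm:code}]
Properties 1 and 3 of Definition~\ref{def:linecode} and the count of lines are immediate. Property 2 is Proposition~\ref{prop:exp} below, and the dimension bound is Proposition~\ref{prop:rate}. It remains to bound the sizes of the orbits.

The set $\Omega_0$ has at most one point per frame. The map $(B,v)\mapsto(B,v^{[f]}+v)$ commutes with $\Gamma$ and is at most $q^3$-to-one. It sends $\Omega_\ell$ onto $\Omega_{\ell-1}$, so $|\Omega_\ell|\le q^3|\Omega_{\ell-1}|$.

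For the lower bound, write $\pi v=v^{[-1]}$. The group $\Gamma$ contains $1+E_{12}$, $1+E_{23}$ and $1+E_{31}\pi$, and hence contains $1+E_{32}\pi$ by~(\ref{eq:comm}). If it contains $1+E_{31}\pi^j$, then by~(\ref{eq:comm}) it contains $1+E_{21}\pi^j$ and then $1+E_{31}\pi^{j+1}$. Thus the vectors $(\xi_\ell,0,\xi_\ell^{2^{-j}})^\top$ occur in $\Omega_\ell$ for all $j\ge1$, which gives $|\Omega_\ell|\ge[\bF_2(\xi_\ell):\bF_2]$. Finally, $\xi_1,\dots,\xi_\ell$ lie in $\bF_2(\xi_\ell)$. They are linearly independent over $\bF_2$, since they form a Jordan chain of the linear map $\xi\mapsto\xi^q+\xi$.
\end{proof}

In the rest of this section we fix $\ell$ and drop it from the notation.

\subsection{Expansion}

We use the method of angles between fixed subspaces \cite{DJ02,EJ10}, together with a squaring argument as in \cite{Kna88}. Let $\bfP_i\varphi(x)=\bE_{h\in H_i}\varphi(hx)$ be the orthogonal projection onto the $H_i$-invariant functions on $\Omega$. Let $\bfP_{ij}$ be the orthogonal projection onto the functions invariant under both $H_i$ and $H_j$. Put $\eta=q^{-1/2}$.

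\begin{lemma}
\label{lem:angle}
For $i\ne j$ we have $\|\bfP_i\bfP_j-\bfP_{ij}\|\le\eta$.
\end{lemma}
\begin{proof}
With $\pi v=v^{[-1]}$ as above, (\ref{eq:comm}) gives
\begin{align*}
[h_1(a),h_2(b)]&=1+abE_{13},\\
[h_2(b),h_3(c)]&=1+bcE_{21}\pi,\\
[h_3(c),h_1(a)]&=1+c\sqrt a\,E_{32}\pi.
\end{align*}
In each case the commutators form a central subgroup of $\langle H_i,H_j\rangle$ isomorphic to $\bF_q$. Composing the commutator with any nontrivial character of this subgroup gives a nondegenerate pairing of $H_i$ with $H_j$.

Decompose the complex functions on $\Omega$ according to the characters of the central subgroup. On the trivial component the actions of $H_i$ and $H_j$ commute, so $\bfP_i\bfP_j=\bfP_{ij}$. On any other component $\bfP_{ij}=0$. If $\varphi$ lies in such a component and is $H_j$-invariant, then its $q$ translates under $H_i$ are eigenvectors of $H_j$ with distinct characters. They are therefore orthogonal, and their average $\bfP_i\varphi$ has norm $\eta\|\varphi\|$.
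\end{proof}

\begin{proposition}
\label{prop:exp}
If $\varphi:\Omega\to\bR$ has mean zero and $t\ne t'$, then $\bE_L[\varphi(L(t))\varphi(L(t'))]\le\frac{22}{q}\|\varphi\|^2$.
\end{proposition}
\begin{proof}
Let $\bfT=\bfP_3\bfP_1\bfP_2$, so that $\bfT\varphi(x)=\bE_{a,b,c}\,\varphi(g(a,b,c)x)$. The points $\mathbf u+t\mathbf u'$ and $\mathbf u+t'\mathbf u'$ are independent and uniform in $\bF_q^3$. Hence the expectation in the statement equals $\|\bfT\varphi\|^2$.

Let $\bfD_i=\bfI-\bfP_i$ and $\bfD=\bfD_1+\bfD_2+\bfD_3$. The operator $\bfD_i+\bfD_j$ vanishes on the image of $\bfP_{ij}$. On the orthogonal complement of that image, Lemma~\ref{lem:angle} gives $\|\bfP_i+\bfP_j\|\le1+\|\bfP_i\bfP_j\|\le1+\eta$. Therefore $(\bfD_i+\bfD_j)^2\succeq(1-\eta)(\bfD_i+\bfD_j)$. Summing over the three pairs gives $\bfD^2+\bfD\succeq2(1-\eta)\bfD$, so every nonzero eigenvalue of $\bfD$ is at least $1-2\eta$. Since $\Omega$ is a single orbit, the kernel of $\bfD$ consists of the constants.

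Lemma~\ref{lem:angle} also gives $\|\bfP_i\bfP_j-\bfP_j\bfP_i\|\le2\eta$. Moving $\bfP_i$ to the left end of $\bfT$ and using $\bfD_i\bfP_i=0$, we get $\bfD_3\bfT=0$, $\|\bfD_1\bfT\|\le2\eta$ and $\|\bfD_2\bfT\|\le4\eta$. As $\bfT\varphi$ has mean zero,
\[
(1-2\eta)\|\bfT\varphi\|^2\le\langle\bfT\varphi,\bfD\bfT\varphi\rangle=\sum_{i=1}^3\|\bfD_i\bfT\varphi\|^2\le20\eta^2\|\varphi\|^2 .
\]
The claim follows because $\eta\le1/32$.
\end{proof}

\subsection{Rate}

The goal of this subsection is the following proposition.

\begin{proposition}
\label{prop:rate}
Let $\Omega'=\{(B,v)\in\Omega:B=B_0\}$. Every function $\Omega'\to\bF_q$ extends to a codeword of $C$. Consequently $\dim C\ge|\Omega'|\ge2^{-9f^2}|\Omega|$.
\end{proposition}

\subsubsection{Deforming the Frobenius map}

For a matrix $Z$ with three rows, let $\cM(Z)$ be the matrix with $3f$ rows obtained by stacking the blocks $Z^{[1]},Z^{[2]},\dots,Z^{[f]}$ from top to bottom. The map $\cM$ is additive.

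If $B$ is a frame, then $\cM(B)$ is invertible. To see this, first take the frame formed by the multiples of the three standard basis vectors by an $\bF_2$-basis $\omega_1,\dots,\omega_f$ of $\bF_q$. After reordering rows and columns, $\cM(B)$ is a direct sum of three copies of the nonsingular Moore matrix $(\omega_j^{2^i})_{i,j}$. Every other frame is $BJ$ for some $J\in\mathrm{GL}_{3f}(\bF_2)$, and $\cM(BJ)=\cM(B)J$.

\begin{definition}
Let $Z$ be a $3\times3f$ matrix over a commutative $\bK$-algebra such that $\cM(Z)$ is invertible. For a column vector $y$ of length $3$ over the same algebra, define
\[
\phi_Z(y)=Z\,\cM(Z)^{-1}\cM(y).
\]
\end{definition}

A frame satisfies $B=B^{[f]}$, so $B\cM(B)^{-1}=(0\ \cdots\ 0\ I)$. Also, for an invertible $3\times3$ matrix $A$ we have $\cM(AZ)=\operatorname{diag}(A^{[1]},\dots,A^{[f]})\cM(Z)$. These two facts give
\begin{equation}
\label{eq:phibasic}
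\phi_B(y)=y^{[f]}\qquad\text{and}\qquad\phi_{AZ}(Ay)=A\,\phi_Z(y).
\end{equation}

We now study $\phi_Z$ for $Z$ close to $g(a,b,c)B$. From here on $a,b,c$ are indeterminates and $\cS=\bK[a,b,c]$. Write $E=E_{31}$, and for a matrix $v$ over $\bK$ with three rows put
\[
\Psi v=v+cEv^{[-1]},\qquad A=I+aE_{12}+bE_{23},\qquad A^{-1}=A+abE_{13}.
\]
The entries of $A\Psi v$ are polynomials of degree at most $2$. Evaluating them at a point of $\bF_q^3$ gives $g(a,b,c)v$.

Let $U$ be a $3\times3f$ matrix of further indeterminates. In the power series ring $\cS[[U]]$, give $a,b,c$ weight $1$, and give each entry of $U$ weight $-9$. For a matrix $M$ over this ring, write $\wt M\le j$ if every monomial in every entry has weight at most $j$. Such bounds add under multiplication, and they are preserved by sums and by $U$-adically convergent series.

\begin{lemma}
\label{lem:stable}
Let $B$ be a frame and let $v\in\bK^3$. Put $Z_0=A\Psi B$ and $y_0=A\Psi v$. Then $\cM(Z_0)$ is invertible over $\cS$, and for every $e\ge0$, the $e$th iterate of $\phi_{Z_0+U}$ satisfies
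\[
\wt\,\phi_{Z_0+U}^{\,e}(y_0)\le2 .
\]
\end{lemma}
\begin{proof}
Let $\cN$ be the $f\times f$ block matrix with identity blocks on the diagonal, the block $c^{2^i}E$ in position $(i,i-1)$ for $2\le i\le f$, the block $c^2E$ in position $(1,f)$, and zeros elsewhere. Since $E^2=0$, we have $\cN^2=I$. Define the additive map $\Theta(u)=\cN\cM(u)$. Its blocks are
\begin{equation}
\label{eq:theta}
\Theta(u)_1=u^{[1]}+c^2Eu^{[f]},\qquad\Theta(u)_i=u^{[i]}+c^{2^i}Eu^{[i-1]}\quad(2\le i\le f).
\end{equation}
The factor $\cN$ cancels in the definition of $\phi_Z$, so $\phi_Z(y)=Z\,\Theta(Z)^{-1}\Theta(y)$.

\emph{The unperturbed map.} For a matrix $u$ over $\bK$ we have $(\Psi u)^{[i]}=u^{[i]}+c^{2^i}Eu^{[i-1]}$. Substituting into~(\ref{eq:theta}) and using $E^2=0$ gives
\begin{equation}
\label{eq:thetapsi}
\Theta(\Psi u)_1=u^{[1]}+c^2E(u+u^{[f]}),\qquad\Theta(\Psi u)_i=u^{[i]}\quad(2\le i\le f).
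\end{equation}
In particular $\Theta(\Psi B)=\cM(B)$. It follows that $\cM(\Psi B)$ and $\cM(Z_0)$ are invertible over $\cS$, and hence that $\cM(Z_0+U)$ is invertible over $\cS[[U]]$. Next, $\Psi B=B^{[f]}+cEB^{[f-1]}$, so $(\Psi B)\cM(B)^{-1}=(0\ \cdots\ 0\ \ cE\ \ I)$. Together with~(\ref{eq:thetapsi}), this shows that for all $u\in\bK^3$,
\begin{equation}
\label{eq:mainterm}
(\Psi B)\,\cM(B)^{-1}\,\Theta(\Psi u)=u^{[f]}+cEu^{[f-1]}=\Psi(u^{[f]}).
\end{equation}

\emph{Small errors stay small.} Suppose that $\wt u\le-j$ with $j\ge2$. For $i\ge2$, the term $c^{2^i}Eu^{[i-1]}$ has weight at most $2^{i-1}(2-j)\le4-2j$. The other terms in~(\ref{eq:theta}) obey the same bound. Thus
\begin{equation}
\label{eq:contract}
\wt u\le-j\quad\Longrightarrow\quad\wt\Theta(u)\le4-2j .
\end{equation}
Let $U'=A^{-1}U$, so that $\wt U'\le-7$ and $\wt\Theta(U')\le-10$. The matrix $\cM(B)$ has entries in $\bK$. Expanding in a geometric series therefore gives
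\[
\Theta(\Psi B+U')^{-1}=\bigl(\cM(B)+\Theta(U')\bigr)^{-1}=\cM(B)^{-1}+R,\qquad\wt R\le-10.
\]
Now let $y=\Psi u+z$ with $u\in\bK^3$ and $\wt z\le-5$. Then
\[
\phi_{\Psi B+U'}(y)=\bigl(\Psi B+U'\bigr)\bigl(\cM(B)^{-1}+R\bigr)\bigl(\Theta(\Psi u)+\Theta(z)\bigr).
\]
By~(\ref{eq:thetapsi}) and~(\ref{eq:contract}), the first summands of the three factors have weights at most $1,0,2$, and the second summands have weights at most $-7,-10,-6$. In each factor the second bound is smaller than the first by at least $8$. So every product that involves a second summand has weight at most $3-8=-5$. The remaining product is~(\ref{eq:mainterm}). We conclude that
\[
\phi_{\Psi B+U'}(y)=\Psi(u^{[f]})+z',\qquad\wt z'\le-5,
\]
which has the same form as $y$.

By induction, $\wt\phi^{\,e}_{\Psi B+U'}(\Psi v)\le1$ for every $e$. By~(\ref{eq:phibasic}), $\phi^{\,e}_{Z_0+U}(y_0)=A\,\phi^{\,e}_{\Psi B+U'}(\Psi v)$, and the lemma follows.
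\end{proof}

\subsubsection{Extracting codewords}

Let $Z$ be a $3\times3f$ matrix of indeterminates, let $y=(y_1,y_2,y_3)^\top$ be a vector of indeterminates, and let $\cR=\bK[Z,1/\det\cM(Z)]$. Fix $Q=2^e$ and a polynomial $P\in\bK[y]$ of degree at most $Q$. Define
\[
G(Z,y)=P(\phi_Z^{\,e}(y)).
\]
The entries of $\phi_Z(y)$ are $\cR$-linear combinations of the powers $y_j^{2^i}$ with $i\ge1$. By induction on $e$, it follows that $G\in\cR[y_1^Q,y_2^Q,y_3^Q]$.

Let $\Lambda=\{0,\dots,Q-1\}^{9f}$. Write $G$ as a polynomial divided by a power of $(\det\cM(Z))^Q$, and sort the monomials of the numerator by their exponents in $Z$ modulo $Q$. Since $\bK$ is perfect, this gives elements $G_\mu\in\cR[y]$ with
\begin{equation}
\label{eq:cartier}
G(Z,y)=\sum_{\mu\in\Lambda}Z^\mu\,G_\mu(Z,y)^Q .
\end{equation}

\begin{lemma}
\label{lem:degree}
Let $Z_0$ and $y_0$ be as in Lemma~\ref{lem:stable}. For every $\mu\in\Lambda$, the element $G_\mu(Z_0,y_0)$ is a polynomial in $a,b,c$ of degree less than $100f$.
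\end{lemma}
\begin{proof}
Because $\cM(Z_0)$ is invertible over $\cS$, the element $p_\mu=G_\mu(Z_0,y_0)$ lies in $\cS$. Expand
\[
G(Z_0+U,y_0)=\sum_\nu D_\nu U^\nu,\qquad D_\nu\in\cS.
\]
By Lemma~\ref{lem:stable}, this series has weight at most $2\deg P\le2Q$. Hence $\deg D_\nu\le9|\nu|+2Q$.

Substitute $Z=Z_0+U$ and $y=y_0$ in~(\ref{eq:cartier}), and reduce modulo the $Q$th powers of the entries of $U$. Raising to the power $Q$ is additive, so $G_\mu(Z_0+U,y_0)^Q$ reduces to $p_\mu^Q$. We obtain
\[
\sum_{\nu\in\Lambda}D_\nu U^\nu=\sum_{\mu\in\Lambda}(Z_0+U)^\mu\,p_\mu^Q .
\]
Both sides have degree less than $Q$ in each entry of $U$, so this is an equality of polynomials over $\cS$. Setting $U=Z-Z_0$ shows that $p_\mu^Q$ is the coefficient of $Z^\mu$ in $\sum_{\nu\in\Lambda}D_\nu(Z-Z_0)^\nu$. The entries of $Z_0$ have degree at most $2$, and $|\nu|\le9fQ$. Therefore
\[
Q\deg p_\mu\le\max_{\nu\in\Lambda}\,(9|\nu|+2Q+2|\nu|)\le(99f+2)Q<100fQ.\qedhere
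\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rate}]
Let $C_{\bK}$ be defined like $C$, but with $\bK$-valued functions and polynomials over $\bK$. The two spaces are cut out by the same linear equations over $\bF_q$. So it suffices to show that the restriction map $C_{\bK}\to\bK^{\Omega'}$ is surjective.

Let $w':\Omega'\to\bK$ be given, and choose $Q=2^e\ge|\Omega'|$. The vectors $v^{[ef]}$ for $(B_0,v)\in\Omega'$ are distinct. By interpolation there is a polynomial $P$ of degree at most $Q$ with $P(v^{[ef]})=w'(B_0,v)^Q$ for all $(B_0,v)\in\Omega'$. Form the elements $G_\mu$ from this $P$, and define
\[
w(B,v)=\sum_{\mu\in\Lambda}(B_0^\mu)^{1/Q}\,G_\mu(B,v)\qquad\text{for }(B,v)\in\Omega,
\]
where $B_0^\mu\in\bK$ is the value of the monomial $Z^\mu$ at $B_0$.

For $x=(B,v)\in\Omega$, the function $(a,b,c)\mapsto G_\mu(g(a,b,c)x)$ on $\bF_q^3$ is given by the polynomial $G_\mu(Z_0,y_0)$. So $w\in C_{\bK}$ by Lemma~\ref{lem:degree}. On $\Omega'$, equations~(\ref{eq:cartier}) and~(\ref{eq:phibasic}) give
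\[
w(B_0,v)^Q=G(B_0,v)=P(v^{[ef]})=w'(B_0,v)^Q.
\]
Hence $w$ extends $w'$.

Finally, $\Gamma$ is transitive on $\Omega$, so all nonempty fibers of the map $(B,v)\mapsto B$ have the same size. This gives $|\Omega'|\ge2^{-9f^2}|\Omega|$.
\end{proof}

\section{Grassmannian expanders from line codes}
\label{sec:grass}

\subsection{Construction}
\label{sec:triples}

Let $(\Omega,\cL,C)$ be any $(q,m,\gamma)$-line code, with $q$ a power of $2$, such that
\begin{equation}
\label{eq:small}
\theta:=\sqrt{\gamma+2m/q}\le\frac1{128m^3}.
\end{equation}
Partition $\bF_q$ into sets $I_1,\dots,I_m$, each of size at least $q/(2m)$, and put $I_{m+1}=I_1$. Let $V$ be the $\bF_q$-dual space of $C$. We use two kinds of \textbf{labels}. Each label $\sigma$ has a value $\iota(\sigma)\in V$, and distinct labels may have the same value.
\begin{itemize}
\item A label $(\alpha,x)\in\bF_q\times\Omega$ has as its value the functional $w\mapsto\alpha w(x)$.
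\item A label $(L,j,u)\in\cL\times\{2,\dots,m\}\times\bF_q^m$ has as its value the functional that sends $w$ to the dot product of $u$ with the coefficient vector of the polynomial $w\circ L$.
\end{itemize}

\begin{definition}
\label{def:triples}
Sample $L\in\cL$, and for $1\le j\le m+1$ sample $t_j\in I_j$ and $\alpha_j\in\bF_q$, all uniformly and independently. Put
\[
u_j=\sum_{i\le j}\alpha_i\,(1,t_i,\dots,t_i^{m-1}),\qquad p_j=(\alpha_j,L(t_j)),
\]
and define the partial sum labels
\[
s_1=p_1,\qquad s_j=(L,j,u_j)\quad(2\le j\le m),\qquad s_{m+1}=(L,m,u_{m+1}).
\]
Choose $j$ uniformly from $\{2,\dots,m+1\}$, and let $(\sigma_1,\sigma_2,\sigma_3)$ be the triple $(s_{j-1},p_j,s_j)$ in uniformly random order. The \textbf{label graph} $\bfG$ is the law of $(\sigma_1,\sigma_2)$.
\end{definition}

By construction $\iota(s_j)=\sum_{i\le j}\iota(p_i)$, so $\iota(\sigma_1)+\iota(\sigma_2)+\iota(\sigma_3)=0$. The points $t_1,\dots,t_m$ are distinct, so by the Vandermonde determinant $u_m$ is uniform in $\bF_q^m$ and independent of $(L,\alpha_{m+1},t_{m+1})$. The same is then true of $u_{m+1}$. Because $s_{m+1}$ carries the index $m$, the labels $s_m$ and $s_{m+1}$ have the same distribution.

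\subsection{Expansion}

Fix a real function $F$ on the labels, and consider the random variables $A_j=F(p_j)$ and $S_j=F(s_j)$. Each $p_j$ is uniform in $\bF_q\times\Omega$, so the numbers $\bar a=\bE A_j$ and $a=\|A_j\|$ do not depend on $j$.

\begin{lemma}
\label{lem:decor}
For $2\le j\le m+1$,
\[
|\langle A_j-\bar a,S_{j-1}\rangle|\le\theta\,\|A_j-\bar a\|\,\|S_{j-1}\|.
\]
For $j=m+1$, the same bound also holds with $S_{m+1}$ in place of $S_{j-1}$.
\end{lemma}
\begin{proof}
In each case the second random variable is independent of $(\alpha_j,t_j)$ conditioned on $L$. So we may replace $A_j-\bar a$ in the inner product by its conditional expectation
\[
\bE[A_j-\bar a\mid L]=\frac1{|I_j|}\sum_{t\in I_j}\varphi(L(t)),\qquad\text{where }\varphi(x)=\bE_\alpha F(\alpha,x)-\bar a.
\]
The function $\varphi$ has mean zero, and $\|\varphi\|\le\|A_j-\bar a\|$. By Definition~\ref{def:linecode}, the displayed average has second moment at most $(\gamma+1/|I_j|)\|\varphi\|^2\le\theta^2\|\varphi\|^2$. The Cauchy--Schwarz inequality finishes the proof.
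\end{proof}

\begin{proposition}
\label{prop:label}
The label graph satisfies $\lambda(\bfG)\le\frac12-\frac1{100m^5}$.
\end{proposition}
\begin{proof}
Let $\bfW$ be the random walk operator of $\bfG$, and let $K=\max_j\|S_j\|$. Since $\|S_{m+1}\|=\|S_m\|$, the maximum is attained at some $j\le m$. Since $S_1=A_1$, we have $a\le K$, and hence $\|F\|\le K$.

\emph{The second largest eigenvalue.} Suppose that $\bar a=0$. For $2\le j\le m+1$, let $R_j=S_j-S_{j-1}-A_j$, and let $H=\max_j\|R_j\|$. By Lemma~\ref{lem:decor},
\[
a^2=\langle A_{m+1},\,S_{m+1}-S_m-R_{m+1}\rangle\le a(2\theta K+H),
\]
so $a\le H+2\theta K$. We also have $\|S_j\|\le\|S_{j-1}\|+a+H$. Therefore
\[
K\le m(a+H)\le2mH+2m\theta K,
\]
and~(\ref{eq:small}) gives $K\le4mH$. Now apply~(\ref{eq:heron}) with $(x,y,z)=(S_{j-1},A_j,S_j)$, take expectations, and sum over $j$. Using Lemma~\ref{lem:decor} and~(\ref{eq:small}) again,
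\[
m\bigl(6\langle F,\bfW F\rangle-3\|F\|^2\bigr)=\sum_{j=2}^{m+1}\bigl(4\langle S_{j-1},A_j\rangle-\|R_j\|^2\bigr)\le4m\theta K^2-\frac{K^2}{16m^2}\le-\frac{\|F\|^2}{32m^2}.
\]
The condition $\bar a=0$ defines a subspace of codimension one. By the Courant--Fischer theorem, the second largest eigenvalue of $\bfW$ is at most $\frac12-\frac1{192m^3}$.

\emph{The smallest eigenvalue.} Now let $F$ be arbitrary. Let $R'_j=S_{j-1}+A_j+S_j$ and $H'=\max_j\|R'_j\|$. The numbers $d_j=2\bE S_j+\bar a$ satisfy
\[
d_1=3\bar a,\qquad d_{j-1}+d_j=2\bE R'_j\quad(2\le j\le m),\qquad d_m=\bE R'_{m+1}.
\]
Hence $3|\bar a|\le2mH'$. Next,
\[
\|A_{m+1}-\bar a\|^2=\langle A_{m+1}-\bar a,\,R'_{m+1}-S_m-S_{m+1}\rangle,
\]
so Lemma~\ref{lem:decor} gives $\|A_{m+1}-\bar a\|\le H'+2\theta K$. Together these imply $a\le(2m/3+1)H'+2\theta K$. As before $\|S_j\|\le\|S_{j-1}\|+a+H'$, and since $m\ge2$ we get
\[
K\le m(a+H')\le2m^2H'+2m\theta K.
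\]
Thus $K\le4m^2H'$, and
\[
m\bigl(6\langle F,\bfW F\rangle+3\|F\|^2\bigr)=\sum_{j=2}^{m+1}\|R'_j\|^2\ge\frac{\|F\|^2}{16m^4}.
\]
Every eigenvalue of $\bfW$ is therefore at least $-\frac12+\frac1{96m^5}$.
\end{proof}

\subsection{Sparsity}

We now apply this construction to the codes of Section~\ref{sec:code}.

\begin{theorem}
\label{thm:grass}
Fix $f\ge128$, and put $m=100f$. For every $n\ge f$, there is an explicit rank-1 Grassmannian complex $X$ in $\bF_2^n$ that is $(m+22)2^{-f}$-biased and satisfies
\[
|X(0)|+|X(1)|=O_f(n)\qquad\text{and}\qquad\lambda(X)\le\frac12-\frac1{100m^5}.
\]
\end{theorem}
\begin{proof}
Let $q=2^f$. In Theorem~\ref{thm:code}, take the least $\ell$ with $|\Omega_\ell|\ge2^{9f^2}n$. Then $|\Omega_\ell|\le q^32^{9f^2}n$. We obtain a $(q,m,22/q)$-line code with $O_f(n)$ lines and $\dim C\ge n$. Condition~(\ref{eq:small}) reads $2^{14}m^6(2m+22)\le2^f$. For $f=128$ the left side is less than $2^{14+84+15}$, and it grows by a factor less than $2$ whenever $f$ increases by one. So the condition holds.

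Choose an $\bF_2$-linear surjection $\rho:V\to\bF_2^{n-f}$. Sample $(\sigma_1,\sigma_2,\sigma_3)$ as in Definition~\ref{def:triples}. Independently, sample a uniformly random triple $(z_1,z_2,z_3)$ of nonzero vectors in $\bF_2^f$ with sum zero. Put
\[
x_i=\bigl(\rho(\iota(\sigma_i)),\,z_i\bigr)\in\bF_2^n.
\]
The vectors $x_1,x_2,x_3$ are nonzero and sum to zero, so they are the nonzero elements of a $2$-dimensional subspace. Let $X$ be the law of this subspace. Each line contributes $O_f(1)$ subspaces, so $X$ has size $O_f(n)$.

The triple $(x_1,x_2,x_3)$ is exchangeable, so $\bfG_X$ is the law of $(x_1,x_2)$. This is a projection of the tensor product of the label graph with the complete graph on $q-1$ vertices. The latter has expansion $1/(q-2)$. The bound on $\lambda(X)$ now follows from Proposition~\ref{prop:label} and Lemma~\ref{lem:standard}.

To bound the bias, let $(u,u')\in\bF_2^{n-f}\times\bF_2^f$ be nonzero. If $u'\ne0$, then the independent factor $\bE(-1)^{u'\cdot z_1}$ has absolute value $1/(q-1)$, which is small enough. Otherwise $u\ne0$, and there is a nonzero codeword $w$ such that $u\cdot\rho(\psi)=\Tr_{\bF_q/\bF_2}\psi(w)$ for all $\psi\in V$. Condition on the index $j$ and the ordering in Definition~\ref{def:triples}. Then $\iota(\sigma_1)(w)=\sum_{i\in J}\alpha_iw(L(t_i))$ for a fixed nonempty set $J$. Averaging over the $\alpha_i$ shows that the character has mean $\Pr[w(L(t_i))=0\text{ for all }i\in J]$. By Lemma~\ref{lem:distance}, this is at most $(m+22)/q$.

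It remains to check explicitness. By Theorem~\ref{thm:code}, all coordinates lie in a field of degree $O_f(n)$ over $\bF_2$. The elements $\xi_1,\dots,\xi_\ell$ are found by factoring polynomials of degree $q$, which takes deterministic polynomial time in characteristic $2$. We then list $\Omega_\ell$ by breadth-first search, compute $C$ by Gaussian elimination, and enumerate the $O_f(n)$ outcomes of the sampling procedure.
\end{proof}

\section{Simplicial HDXs of logarithmic degree}
\label{sec:simp}

For $X$ as in Theorem~\ref{thm:grass}, the complex $\Cay(\bF_2^n,X)$ already proves Theorem~\ref{thm:maininf} in rank $2$. To reach higher ranks we take a weighted product with a complete complex. This follows the approach of \cite{LMY20,Gol21}, starting from triangles where those works start from edges.

\begin{definition}
\label{def:urn}
Let $X$ be a rank-1 Grassmannian complex in $\bF_2^{n'}$, let $r\ge2$, and let $b=\lceil\log_2(2r+2)\rceil$. Sample a triangle $\tau$ of $\Cay(\bF_2^{n'},X)$, and fill an urn with two balls for each of its three vertices. Draw $r+1$ times, each time returning the drawn ball together with one new copy of it. Call the results $v_0,\dots,v_r$. Independently, sample distinct uniformly random $z_0,\dots,z_r\in\bF_2^b$. Let $Y^r(X)$ be the rank-$r$ complex with random top face $\{(v_0,z_0),\dots,(v_r,z_r)\}$.
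\end{definition}

\begin{proposition}
\label{prop:urn}
If $X$ is $\epsilon$-biased, then $Y=Y^r(X)$ is a Cayley complex over $\bF_2^{n'+b}$ of degree $O_r(|X(1)|)$, and
\[
\lambda^{(-1)}(Y)\le\frac{3+4\epsilon}7,\qquad\lambda^{(i)}(Y)\le\frac{3+2\lambda(X)}{i+8}\quad(0\le i\le r-2).
\]
\end{proposition}
\begin{proof}
Translation invariance is clear. A face that contains $(v,z)$ is a subset of $\tau\times\bF_2^b$ for one of the $3|X(1)|$ triangles $\tau$ that contain $v$. This gives the degree bound.

The draws from a P\'olya urn are exchangeable. So the link graph of a face with $k=i+1$ vertices is the law of the next two pairs $(v_j,z_j)$, conditioned on the first $k$. This graph is a tensor product. One factor is the complete graph on $2^b-k$ vertices, whose expansion is at most $1/(r+2)\le3/(i+8)$. The other factor is the conditional law of $(v_k,v_{k+1})$. Let $\bfW$ be its random walk operator.

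Let $O=\{v_0,\dots,v_{k-1}\}$. A sequence of draws has the same likelihood under every triangle that contains its values. So if we also condition on $v_k=x$, then $\tau$ is distributed as a random triangle conditioned to contain $O\cup\{x\}$. At that moment the urn holds $k+7$ balls. Therefore, up to an additive constant that does not depend on $x$,
\[
\bfW F(x)=\frac{F(x)+2\,\bfT F(x)}{k+7},\qquad\text{where }\bfT F(x)=\bE\Bigl[\,\sum_{y\in\tau\setminus O}F(y)\Bigm|\tau\supseteq O\cup\{x\}\Bigr].
\]
The nontrivial eigenvalues of $\bfW$ are its eigenvalues on functions modulo constants.

If $k=0$, then $\bfT$ is the identity plus twice the random walk on the underlying graph of $\Cay(\bF_2^{n'},X)$. By Lemma~\ref{lem:standard}, the nontrivial eigenvalues of $\bfW$ have the form $(3+4\mu)/7$ with $|\mu|\le\epsilon$.

If $k\ge1$, then every function on the state space is the sum of a function that is constant outside $O$ and a function of mean zero that vanishes on $O$. The operator $\bfT$ sends functions of the first kind to constants, so they contribute the eigenvalue $1/(k+7)$. Now let $F$ be of the second kind. Conditioned on lying outside $O$, the draw $v_k$ is a uniformly random vertex of $\tau\setminus O$. Hence $\bfT F$ vanishes on $O$. There are three cases.
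\begin{itemize}
\item If $|O|=3$, then $F=0$.
\item If $|O|=2$, then $\bfT F=F$, which gives the eigenvalue $3/(k+7)$.
\item If $O=\{v\}$, then the other states form the set $v+X(0)$, on which $\bfT$ is the identity plus the random walk on $\bfG_X$. This gives eigenvalues $(3+2\mu)/(k+7)$ with $|\mu|\le\lambda(X)$.\qedhere
\end{itemize}
\end{proof}

\begin{theorem}
\label{thm:main}
For every $r\ge2$ and every $n\ge128+\lceil\log_2(2r+2)\rceil$, there is an explicit rank-$r$ Cayley complex $Y$ over $\bF_2^n$ with degree $O_r(n)$ and
\[
\lambda(Y)\le\frac12-2^{-80}.
\]
Moreover, $\lambda^{(i)}(Y)<4/(i+8)$ for all $0\le i\le r-2$.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:grass} with $f=128$ in dimension $n'=n-\lceil\log_2(2r+2)\rceil$. Since $m<2^{14}$, the resulting complex $X$ is $2^{-100}$-biased and has $\lambda(X)\le1/2-2^{-77}$. Take $Y=Y^r(X)$ and apply Proposition~\ref{prop:urn}.
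\end{proof}

\section{Homology}
\label{sec:hom}

We finish by applying Golowich's quotienting procedure to our complexes. For a rank-1 Grassmannian complex $X$, let $h(X)$ be the dimension of the space of linear dependencies among the vectors of $X(0)$, modulo the span of the three-term dependencies given by $X(1)$.

\begin{theorem}[{\cite[Section 7.1]{Gol23}}]
\label{thm:gol}
Let $X$ be a rank-1 Grassmannian complex whose vertices span an $\bF_2$-vector space $V$. Then $\dim H_1(\Cay(V,X);\bF_2)\ge h(X)$. If $|V|\ge|X(0)|^2/2+|X(0)|/2+2$, then $V$ has a quotient of dimension $\dim V-1$ in which the image $X'$ of $X$ is isomorphic to $X$ as a poset and satisfies $h(X')=h(X)+1$.
\end{theorem}

\begin{corollary}
\label{cor:hom}
For infinitely many $N=2^k$, there is a rank-2 Cayley complex $Y$ over $\bF_2^k$ with $\lambda(Y)\le1/2-2^{-80}$ and $\dim H_1(Y;\bF_2)=\Omega(\sqrt N)$.
\end{corollary}
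\begin{proof}
Start with the complex $X$ in $\bF_2^n$ from Theorem~\ref{thm:grass} with $f=128$. Take quotients as in Theorem~\ref{thm:gol} for as long as its hypothesis holds, keeping the same weights. We end with a complex $X'$ in a space $\bF_2^k$, where $n\le|X(0)|\le2^k=O(n^2)$. Thus $h(X')\ge n-k=\Omega(2^{k/2})$.

The graph $\bfG_{X'}$ is isomorphic to $\bfG_X$. The bias does not increase, because nontrivial characters of a quotient pull back to nontrivial characters of $\bF_2^n$. So $Y=\Cay(\bF_2^k,X')$ has the required properties.
\end{proof}

\begin{thebibliography}{LMSY23}

\bibitem[And86]{And86} G.~W. Anderson. $t$-motives. \emph{Duke Mathematical Journal}, 53, 1986.

\bibitem[AR94]{AR94} N.~Alon and Y.~Roichman. Random Cayley graphs and expanders. \emph{Random Structures \& Algorithms}, 5, 1994.

\bibitem[Chr79]{Chr79} G.~Christol. Ensembles presque p\'eriodiques $k$-reconnaissables. \emph{Theoretical Computer Science}, 9, 1979.

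\bibitem[CK23]{CK23} P.-E. Caprace and M.~Kassabov. Tame automorphism groups with property (T) and alternating quotients. \emph{Transactions of the AMS}, 376, 2023.

\bibitem[Con19]{Con19} D.~Conlon. Hypergraph expanders from Cayley graphs. \emph{Israel Journal of Mathematics}, 233, 2019.

\bibitem[CTZ20]{CTZ20} D.~Conlon, J.~Tidor, and Y.~Zhao. Hypergraph expanders of all uniformities from Cayley graphs. \emph{Proceedings of the London Mathematical Society}, 121, 2020.

\bibitem[DJ02]{DJ02} J.~Dymara and T.~Januszkiewicz. Cohomology of buildings and of their automorphism groups. \emph{Inventiones Mathematicae}, 150, 2002.

\bibitem[DLW25]{DLW25} Y.~Dikstein, S.~Liu, and A.~Wigderson. Sparser abelian high dimensional expanders. In \emph{CCC}, 2025. arXiv:2411.08839.

\bibitem[DLZ25]{DLZ25} I.~Dinur, S.~Liu, and R.~Y. Zhang. New codes on high dimensional expanders. In \emph{CCC}, 2025. arXiv:2308.15563.

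\bibitem[EJ10]{EJ10} M.~Ershov and A.~Jaikin-Zapirain. Property (T) for noncommutative universal lattices. \emph{Inventiones Mathematicae}, 179, 2010.

\bibitem[Gol21]{Gol21} L.~Golowich. Improved product-based high-dimensional expanders. In \emph{APPROX/RANDOM}, 2021.

\bibitem[Gol23]{Gol23} L.~Golowich. From Grassmannian to simplicial high-dimensional expanders. In \emph{FOCS}, 2023. arXiv:2305.02512.

\bibitem[Kee08]{Kee08} D.~S. Keeler. Fujita's conjecture and Frobenius amplitude. \emph{American Journal of Mathematics}, 130, 2008.

\bibitem[Kna88]{Kna88} S.~Knabe. Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets. \emph{Journal of Statistical Physics}, 52, 1988.

\bibitem[KO18]{KO18} T.~Kaufman and I.~Oppenheim. Construction of new local spectral high dimensional expanders. In \emph{STOC}, 2018.

\bibitem[KT26]{KT26} S.~Kopparty and I.~Tamo. Algebraic expander codes. arXiv:2603.24788, 2026.

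\bibitem[Li26]{Li26} A.~Li. Good multiplicative locally testable codes from coset complexes over matrix algebras. arXiv:2612.16305, 2026.

\bibitem[LMSY23]{LMSY23} S.~Liu, S.~Mohanty, T.~Schramm, and E.~Yang. Local and global expansion in random geometric graphs. In \emph{STOC}, 2023.

\bibitem[LMY20]{LMY20} S.~Liu, S.~Mohanty, and E.~Yang. High-dimensional expanders from expanders. In \emph{ITCS}, 2020.

\bibitem[Mae26]{Mae26} Y.~Maeda. Asymptotically good codes from Siegel modular varieties. arXiv:2611.14125, 2026.

\bibitem[Mao26]{Mao26} S.~Mao. Abelian Cayley high-dimensional expanders with polylogarithmic degree. arXiv:2609.08937, 2026.

\bibitem[Opp18]{Opp18} I.~Oppenheim. Local spectral expansion approach to high dimensional expanders part I: Descent of spectral gaps. \emph{Discrete \& Computational Geometry}, 59, 2018.

\bibitem[Smi97]{Smi97} K.~E. Smith. Fujita's freeness conjecture in terms of local cohomology. \emph{Journal of Algebraic Geometry}, 6, 1997.

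\bibitem[TVZ82]{TVZ82} M.~A. Tsfasman, S.~G. Vl\u{a}du\c{t}, and T.~Zink. Modular curves, Shimura curves, and Goppa codes, better than Varshamov--Gilbert bound. \emph{Mathematische Nachrichten}, 109, 1982.

\end{thebibliography}

\end{document}
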